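\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trace}{trace}

\title{A characterization of solvable and of well-posed nonlinear boundary conditions for waves}
\author{Claude}
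\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.} We study the wave equation on a bounded Lipschitz domain of dimension at least two, where velocity and normal derivative are coupled at the boundary by an arbitrary closed, coercive relation. We prove that finite energy solutions exist for all data if and only if the relation is maximal, in the sense that it contains every point which is monotonically related to it. Monotonicity is not needed for existence. For a maximal relation it is equivalent to uniqueness, and in its absence an open set of data has a continuum of solutions. Existence and the criterion for uniqueness also hold for elastic bodies without viscosity under non-monotone slip-rate dependent friction, and for Maxwell's equations.
\end{abstract}

{\footnotesize
\noindent\textbf{Keywords and phrases:} Maximal monotone relations, non-monotone boundary conditions, boundary damping, slip-rate dependent friction, Baire category method

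\noindent\textbf{Mathematics subject classification 2020:} 35L20, 47H05, 35A01, 35A02, 74M10\par}

\tableofcontents

\section{Introduction}

Absorbing walls, boundary feedback and friction are modelled by a relation between the velocity and the force at each point of the boundary. The basic example is
\begin{equation}\label{eq:model}
\partial_0^2u-\Delta u=f\ \text{ in }\Omega,\qquad(\partial_0u,-\partial_\nu u)\in g\ \text{ on }\partial\Omega,
\end{equation}
where $\Omega\subseteq\R^n$, $\partial_0$ is the time derivative and $g\subseteq\R^2$. Trostorff \cite{Tro} showed that a boundary condition makes the spatial operator of such a problem maximal monotone precisely if it is given by a maximal monotone relation between the boundary data. This determines the scope of the theory of contraction semigroups. It does not tell us for which $g$ the problem has a solution, or exactly one solution.

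We answer these two questions for $n\ge2$ and for all closed relations $g$ which are coercive, that is, which lie in a sector at infinity. Denote by $g^\mu$ the set of points which are monotonically related to all points of $g$. Maximal monotonicity means $g=g^\mu$, and it turns out that the two inclusions in this equality have separate meanings:
\begin{align*}
\text{\eqref{eq:model} has a solution for all data}\quad&\Longleftrightarrow\quad g^\mu\subseteq g,\\
\text{\eqref{eq:model} has a unique solution for all data}\quad&\Longleftrightarrow\quad g^\mu=g.
\end{align*}
The solutions satisfy the boundary condition almost everywhere and obey the energy equality. The first condition holds for the graph of every coercive continuous function, and even for certain discrete sets. Both equivalences are false for $n=1$.

Monotone boundary laws have been studied extensively, see e.g.\ \cite{LT,Tro} and, for recent work, \cite{SW}. Without monotonicity, the one-dimensional problem can be solved along characteristics \cite{IP,PV}. For this case Chitour, Marx and Mazanti \cite{CMM} gave criteria for existence and uniqueness for general relations, and their article is the closest predecessor of ours. In higher dimensions the energy estimate gives no compactness for the velocity at the boundary. The existence results known to us for non-monotone laws restore compactness by changing the equations, usually by adding viscosity or boundary inertia \cite{Ion,KS,MOS,PP}. We are not aware of an earlier existence theorem for a general continuous law in \eqref{eq:model} with $n\geq2$, nor of a proof that uniqueness requires monotonicity.

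Our proof makes use of the lack of compactness. Waves of arbitrarily small energy can change the velocity at the boundary while almost preserving the force, and vice versa. The first effect is due to glancing waves, which also cause the loss of regularity of traces in the Neumann problem \cite{Tat}. We use these waves in the Baire category method for differential inclusions, in the form found in \cite{Kir,DLS}. The idea of starting from a monotone modification of the law is taken from the theory of forward-backward diffusion \cite{Zha,KY}, which goes back to \cite{Hol}. Splitting along coordinate directions is the basic operation of separate convexity \cite{Tar}. In our problem the perturbations are not localized, since they are reflected back to the boundary. We control their interaction by random signs, and we absorb the remaining error by solving a monotone problem whose law varies from point to point.

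Section 2 contains the geometry of relations with $g^\mu\subseteq g$ and the linear theory for acoustic, elastic and electromagnetic waves. The main results, Theorems \ref{thm:main} and \ref{thm:alt}, are proved in Section 3, up to the construction of the oscillating waves, which is carried out in Section 4. In Section 5 we apply them to boundary damping and to friction.

All spaces are real. Inner products are written $\ip{\cdot}{\cdot}$. For a pair $z=(v,\sigma)\in\R^m\times\R^m$ we set
\[
[z]\coloneqq v\cdot\sigma,\qquad s(z)\coloneqq\sigma+v,\qquad y(z)\coloneqq\sigma-v,
\]
so that $4[z]=|s(z)|^2-|y(z)|^2$. These are Minty's coordinates \cite{Min}: a set of pairs is monotone if and only if on this set $y$ is a nonexpansive function of $s$.

\section{The framework}

\subsection{Maximal relations}

\begin{defn*}
The \emph{monotone polar} of $g\subseteq\R^2$ (see \cite{MLS}) is the closed set
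\[
g^\mu\coloneqq\{p\in\R^2\,|\,[p-q]\ge0\text{ for all }q\in g\}.
\]
Thus $g$ is monotone if $g\subseteq g^\mu$, and maximal monotone if $g=g^\mu$. We call $g$ \emph{maximal} if $g^\mu\subseteq g$. We call $g$ \emph{coercive} if there are $c,C>0$ with $ab\ge c(a^2+b^2)-C$ for all $(a,b)\in g$.
\end{defn*}

\begin{rem}\label{rem:onto}
If $1+g$ is onto, i.e.\ if $s$ maps $g$ onto $\R$, then $g$ is maximal. Indeed, for $p\in g^\mu$ choose $q\in g$ with $s(q)=s(p)$. Then $0\le4[p-q]=-|y(p-q)|^2$, so $p=q$. This applies to every connected set on which $a+b$ is unbounded from above and from below.
\end{rem}

For the rest of this subsection let $g$ be closed, coercive and maximal. In particular $g\neq\emptyset$. We define
\[
h_+(s)\coloneqq\sup_{q\in g}\big(y(q)-|s-s(q)|\big),\qquad h_-(s)\coloneqq\inf_{q\in g}\big(y(q)+|s-s(q)|\big)
\]
and the following subsets of $\R^2$:
\[
S\coloneqq\{h_-(s)\le y\le h_+(s)\},\qquad U\coloneqq\{h_-(s)<y<h_+(s)\},\qquad K\coloneqq U\cup g^\mu.
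\]

\begin{lem}\label{lem:env}
The functions $h_\pm$ are nonexpansive, and there are $k\in[0,1)$ and $L\geq0$ with
\[
-k|s|-L\le h_-(s)\le h_+(s)\le k|s|+L\qquad(s\in\R).
\]
Moreover $g^\mu=\{h_-(s)=y=h_+(s)\}$, $g\subseteq S$ and $g^\mu\subseteq S^\mu$. The open set $U$ is empty if and only if $g$ is monotone.
\end{lem}

\begin{proof}
By coercivity, $|y|\le k|s|+L$ on $g$ for some $k<1$ and $L$. This gives the two outer inequalities. Hence $h_\pm$ are finite and nonexpansive. Put $U_+\coloneqq\{y<h_+(s)\}$ and $U_-\coloneqq\{y>h_-(s)\}$, so that $U=U_+\cap U_-$. In the original coordinates,
\begin{equation}\label{eq:quadrants}
U_+=\bigcup_{(a',b')\in g}\{a>a',\,b<b'\},\qquad U_-=\bigcup_{(a',b')\in g}\{a<a',\,b>b'\}.
\end{equation}
Therefore $g^\mu=\R^2\setminus(U_+\cup U_-)=\{h_+(s)\le y\le h_-(s)\}$. Since $g^\mu\subseteq g$, the set $g^\mu$ is monotone and cannot contain two points with the same $s$. This yields $h_-\le h_+$ and the formula for $g^\mu$. The inclusion $g\subseteq S$ holds by definition, and $g^\mu\subseteq S^\mu$ holds because $h_\pm$ are nonexpansive. If $U=\emptyset$, then $g\subseteq S=g^\mu$. If $U\neq\emptyset$, then $g$ is not monotone by \eqref{eq:quadrants}.
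\end{proof}

The next lemma says that $U$ has no outward corners away from $g$. A vector in $\R^2$ is called \emph{axial} if at least one of its two components $a,b$ vanishes.

\begin{lem}\label{lem:split}
Let $p\in U$ and $\dist(p,g)>3\delta>0$. Then there are axial vectors $\zeta\perp\eta$ with $|\zeta|\le|\eta|=\delta$ such that $p-\zeta$ and $p+\zeta\pm\eta$ belong to $U$. If $\delta$ is rational, they can be chosen in $\mathbb{Q}^2$.
\end{lem}

\begin{proof}
After a translation $p=0$. The square $Q=(-2\delta,2\delta)^2$ does not meet $g$. So each quadrant in \eqref{eq:quadrants} intersects $Q$ in the same set as one of the two half-planes defining it. Consequently
\[
R_+\coloneqq Q\setminus U_+=Q\cap\{a\le\alpha,\ b\ge\beta\},\qquad R_-\coloneqq Q\setminus U_-=Q\cap\{a\ge\alpha',\ b\le\beta'\}
\]
for suitable $\alpha,\beta,\alpha',\beta'$. Neither set contains $0$, and $R_+\cap R_-=Q\cap g^\mu=\emptyset$ by maximality.

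If $\pm(\delta,0)\in U$ or $\pm(0,\delta)\in U$, we are done with $\zeta=0$. Suppose that this is not the case. Since $0\notin R_+$, the set $R_+$ contains at most one of these four points, namely $(-\delta,0)$ or $(0,\delta)$. Likewise $R_-$ contains at most one, namely $(\delta,0)$ or $(0,-\delta)$. Replacing $g$ by $-g$ if necessary, we therefore have $(-\delta,0)\in R_+$ and $(0,-\delta)\in R_-$. Thus
\[
-\delta\le\alpha<0,\qquad\beta\le0,\qquad\alpha'\le0,\qquad-\delta\le\beta'<0,
\]
and in particular $Q\cap\{a\ge0,\,b\ge0\}\subseteq U$. The point $(\alpha,\beta')\in Q$ is not in $R_+\cap R_-$, so $\alpha<\alpha'$ or $\beta'<\beta$. In the first case take $\zeta=(t,0)$ and $\eta=(0,\delta)$ with a rational $t\in(\alpha,\alpha')$. In the second case take $\zeta=(0,t)$ and $\eta=(\delta,0)$ with a rational $t\in(\beta',\beta)$.
\end{proof}

\subsection{Weak solutions and their boundary data}

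Let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain with outer normal $\nu$. Let $\Gamma\subseteq\partial\Omega$ be nonempty and relatively open, and let $\Gamma_0\subseteq\partial\Omega\setminus\Gamma$ be closed and possibly empty. The nonlinear law will act on $\Gamma$. We impose the homogeneous Dirichlet condition on $\Gamma_0$ and the natural boundary condition on the rest. We treat three cases simultaneously. In each of them the unknown $u$ has values in $\R^m$.
\begin{description}
\item[(W)] \emph{The wave equation:} $n\ge2$, $m=1$, $G=\grad$ and $\gamma u=u|_\Gamma$.
\item[(E)] \emph{Isotropic elasticity:} $n=m=3$ and $G=\mathsf C^{1/2}\Grad$, where $\Grad$ is the symmetrized gradient and $\mathsf CA=2A+\lambda(\trace A)I$ with $\lambda>-2/3$. Here $\gamma u$ is the tangential part of $u|_\Gamma$.
\item[(M)] \emph{Maxwell's equations for the vector potential:} $n=m=3$, $G=\curl$, and $\gamma u$ is the tangential part of $u|_\Gamma$.
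\end{description}
Let $H=L_2(\Omega)^m$. Let $B$ be $L_2(\Gamma)$ in case (W), and the space of tangential $L_2$-fields on $\Gamma$ otherwise. Let $V$ be the completion of the restrictions to $\overline\Omega$ of $C_c^\infty(\R^n\setminus\Gamma_0)^m$ with respect to
\[
\ip{u}{\phi}_V\coloneqq\ip{u}{\phi}+\ip{Gu}{G\phi}+\ip{\gamma u}{\gamma\phi}.
\]
In the cases (W) and (E) this is a closed subspace of $H^1(\Omega)^m$, by the trace theorem and Korn's inequality. In case (M) it embeds into $H$ by Green's formula for $\curl$. In all cases $\gamma:V\to B$ is bounded with dense range. We fix $T>0$ and put $\Sigma\coloneqq(0,T)\times\Gamma$ and $\B\coloneqq L_2(0,T;B)$. The symbol $\|\cdot\|$ denotes $L_2$-norms on $\Sigma$.

\begin{defn*}
A \emph{weak solution} with \emph{data} $(u_0,u_1,f)\in V\times H\times L_1(0,T;H)$ is a function $u\in C([0,T];V)\cap C^1([0,T];H)$ with $u(0)=u_0$, $\partial_0u(0)=u_1$ and $v\coloneqq\partial_0\gamma u\in\B$, such that for some $\sigma\in\B$
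\[
\partial_0^2\ip{u}{\phi}+\ip{Gu}{G\phi}+\ip{\sigma}{\gamma\phi}=\ip{f}{\phi}\qquad(\phi\in V)
\]
in the sense of distributions on $(0,T)$. The function $\sigma$ is unique, and we call $\tr u\coloneqq(v,\sigma)\in\B^2$ the \emph{trace} of $u$. We set
\[
E_u(t)\coloneqq\tfrac12\big(|\partial_0u(t)|^2+|Gu(t)|^2\big),\qquad\|u\|_E^2\coloneqq\sup_{t\in[0,T]}E_u(t).
\]
\end{defn*}

No relation between $v$ and $\sigma$ has been imposed so far. In case (W) we have $\sigma=-\partial_\nu u$. In case (E), $-\sigma$ is the tangential traction, and the normal traction vanishes on $\Gamma$. In case (M), $\sigma=\nu\times\curl u$. Note that $\|u-\wt u\|_E$ is a metric on the weak solutions with given data. The following fact is standard, cf.\ \cite{WT}.

\begin{prop}\label{prop:lin}
For all data and all $y\in\B$ there is exactly one weak solution with $y(\tr u)=y$. Every weak solution satisfies
\begin{gather}
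E_u(t)+\int_0^t\!\!\int_\Gamma[\tr u]=E_u(0)+\int_0^t\ip{f}{\partial_0u}\qquad(t\in[0,T]),\label{eq:energy}\\
\|u\|_E+\|\tr u\|\le C\big(E_u(0)^{1/2}+|f|_{L_1(0,T;H)}+\|y(\tr u)\|\big).\label{eq:est}
\end{gather}
\end{prop}

\begin{proof}
On $V\oplus H$ define $A(u,w)\coloneqq(-w,F)$ whenever $u,w\in V$, $F\in H$ and $\ip{Gu}{G\phi}+\ip{\gamma w}{\gamma\phi}=\ip{F}{\phi}$ for all $\phi\in V$. Then $1+A$ is monotone, and $2+A$ is onto by the Lax--Milgram lemma. So $-A$ generates a $C_0$-semigroup.

Let first $(u_0,u_1)\in\mathcal D(A)$, and let $f,y$ be smooth in time with compact support in $(0,T)$. Define $\psi(t)\in V$ by $\ip{\psi}{\phi}_V=-\ip{y}{\gamma\phi}$, and solve
\[
\partial_0x+Ax=(\psi-\partial_0\psi,\,f+\psi-\partial_0\psi),\qquad x(0)=(u_0,u_1).
\]
Then $x+(\psi,\psi)=(u,\partial_0u)$ for a weak solution $u\in C^1([0,T];V)\cap C^2([0,T];H)$ with $\sigma=v+y$. Testing with $\partial_0u$ gives \eqref{eq:energy}, and \eqref{eq:est} follows since $[\tr u]=|v|^2+v\cdot y$. As $u$ and $\gamma u$ are recovered from $\partial_0u$ and $v$ by integration, existence together with \eqref{eq:energy} and \eqref{eq:est} extends to all data and all $y$ by density.

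If the data and $y$ vanish, then $t\mapsto\int_0^tu$ is a weak solution of the same problem with the above regularity. It therefore satisfies \eqref{eq:est} and vanishes. This proves uniqueness, so every weak solution is one of those constructed above.
\end{proof}

\begin{lem}\label{lem:dense}
The traces of the weak solutions with $u_0=u_1=0$ and $f\in C_c^\infty((0,T)\times\Omega)^m$ are dense in $\B^2$.
\end{lem}

\begin{proof}
Let $Z$ be the closure of this space of traces. By \eqref{eq:est} we may admit all $f\in L_1(0,T;H)$. For $F\in H$ and $b\in B$ define $w\in V$ by $\ip{w}{\phi}_V=\ip{F}{\phi}-\ip{b}{\gamma\phi}$. If $\theta\in C^\infty[0,T]$ vanishes near $0$, then $\theta w$ is a weak solution with source $\theta''w+\theta(F-w)$ and trace $(\theta'\gamma w,\theta\gamma w+\theta b)$. The elements $w$ obtained for $b=0$ are dense in $V$, so $(\theta'\gamma w,\theta\gamma w)\in Z$ for all $w\in V$. By subtraction $Z$ contains all $(0,\theta b)$, and then all $(\theta'\gamma w,0)$.
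\end{proof}

\subsection{Boundary laws}

For $p=(a,b)\in\R^2$ and $e\in\R^m$ write $pe\coloneqq(ae,be)$. For $M\subseteq\R^2$ let $\wh M\coloneqq M$ in case (W), and
\[
\wh M\coloneqq\{pe\,|\,p\in M,\ e\in\R^3,\ |e|=1\}
\]
in the cases (E) and (M). In case (W) the letter $e$ always stands for the number $1$.

\begin{defn*}
A \emph{boundary law} is a closed, coercive relation $g\subseteq\R^2$. In the cases (E) and (M) we also require that $g=-g$ and that $ab\ge0$ on $g$. A \emph{solution for $g$} is a weak solution with $\tr u\in\wh g$ almost everywhere on $\Sigma$. If $g$ is maximal, a weak solution is called a \emph{relaxed solution} if $\tr u\in\wh S$ a.e., and a \emph{subsolution} if $\tr u\in\wh K$ a.e.
\end{defn*}

Let $g$ be a maximal boundary law. In the cases (E) and (M) we have $0\in g^\mu$, $h_\pm(0)=0$ and $h_+(-s)=-h_-(s)$, and the sets $S$, $U$, $g^\mu$ are symmetric. In all cases $\wh g$ and $\wh{g^\mu}$ are closed, and $\wh K$ is the disjoint union of $\wh U$ and $\wh{g^\mu}$. For unit vectors $e,e'$ we have
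\begin{equation}\label{eq:radial}
[pe-p'e']=\frac{1+e\cdot e'}{2}\,[p-p']+\frac{1-e\cdot e'}{2}\,[p+p'].
\end{equation}
Hence Lemma \ref{lem:env} gives
\begin{equation}\label{eq:polar}
[z-z']\ge0\qquad(z\in\wh{g^\mu},\ z'\in\wh S).
\end{equation}
We now pass a maximal monotone relation through each point of $\wh K$.

\begin{lem}\label{lem:select}
There is a Borel map $\wh K\times\R^m\ni(z,s)\mapsto\Phi_z(s)\in\R^m$ with the following properties, where $M_z\coloneqq\{z'\,|\,y(z')=\Phi_z(s(z'))\}$.
\begin{enumerate}[(a)]
\item $\Phi_z$ is nonexpansive and $|\Phi_z(s)|\le k|s|+L$. In the cases \textup{(E)} and \textup{(M)}, $\Phi_z(s)$ is a multiple of $s$.
\item $z\in M_z\subseteq\wh K$.
\item If $z\in\wh U$, $z_j\in M_z$ and $[z_j-z]\to0$, then $z_j\to z$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $h_\tau\coloneqq(1-\tau)h_-+\tau h_+$. Write $z=pe$ with $p\in K$, where $s(p)\ge0$ in the cases (E) and (M). This determines $p$. We have $y(p)=h_\tau(s(p))$ with $\tau\in(0,1)$, where we choose $\tau=1/2$ if $p\in g^\mu$. Let $\theta\coloneqq\tau(1-\tau)$ and
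\[
h\coloneqq\max\{h_\theta,\min\{y(p),h_{1-\theta}\}\}.
\]
This function is nonexpansive, and its graph $\{y=h(s)\}$ lies in $K$ and contains $p$. If $p\in U$, then $h$ is constant near $s(p)$, so $[p'-p]>0$ for every other point $p'$ of the graph. In case (W) put $\Phi_z\coloneqq h$.

In the other cases replace $h$ by the odd extension of $h|_{[0,\infty)}$. It has the same properties, because $h(0)=0$, $K=-K$, and $s(p)>0$ if $p\in U$. Put $\Phi_z(s)\coloneqq h(|s|)s/|s|$ and $\Phi_z(0)\coloneqq0$. By \eqref{eq:radial}, $M_z$ is monotone, and $[z'-z]>0$ for $z'\in M_z\setminus\{z\}$ if $z\in\wh U$.

It remains to show (c). The function $\omega(s)\coloneqq|s-s(z)|-|\Phi_z(s)-y(z)|$ is continuous, positive for $s\neq s(z)$, and nondecreasing along the rays starting at $s(z)$. So it is bounded away from zero outside each neighbourhood of $s(z)$. Since $\omega(s(z_j))^2\le4[z_j-z]$, the assertion follows.
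\end{proof}

\section{A characterization of existence and uniqueness}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $g$ be a boundary law.
\begin{enumerate}[(a)]
\item In each of the cases \textup{(W)}, \textup{(E)}, \textup{(M)}, if $g$ is maximal, then there is a solution for $g$ for all data. It is unique for all data if and only if $g$ is, in addition, monotone.
\item Let $\Gamma_0=\emptyset$. Consider case \textup{(W)}, or case \textup{(E)} with $\Gamma$ contained in a plane. Then a solution exists for all data if and only if $g$ is maximal. A unique solution exists for all data if and only if $g$ is maximal monotone.
\end{enumerate}
\end{thm}

Since the state at time $T$ lies in $V\times H$, the solutions in (a) can be continued to $[0,\infty)$. Part (a) is contained in the following more precise statement.

\begin{thm}\label{thm:alt}
Let $g$ be a maximal boundary law. For any given data, solutions for $g$ exist, and they are $\|\cdot\|_E$-dense in the set of relaxed solutions. Exactly one of the following alternatives holds.
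\begin{enumerate}[(i)]
\item There is a solution whose trace lies in $\wh{g^\mu}$ a.e. It is the only relaxed solution.
\item There are at least continuum many solutions, and none of them is isolated.
\end{enumerate}
The data of type \textup{(ii)} form an open set. If $g$ is monotone, this set is empty. Otherwise it contains data with $u_0=u_1=0$ and $f\in C_c^\infty((0,T)\times\Omega)^m$.
\end{thm}

The assumption $n\ge2$ enters only through the next proposition, which is proved in Section 4.

\begin{prop}\label{prop:osc}
Let $\xi=(\xi_1,\xi_2)\in\B^2$ with $|\xi_1||\xi_2|=0$ a.e. Then there are weak solutions $w_j$ with vanishing data and measurable functions $\chi_j:\Sigma\to\{-1,1\}$ such that
\[
\|w_j\|_E\to0\quad\text{and}\quad\|\tr w_j-\chi_j\xi\|\to0.
\]
\end{prop}

Until the end of the proof of Theorem \ref{thm:alt}, $g$ is a maximal boundary law. We first show that approximate subsolutions can be corrected.

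\begin{lem}\label{lem:correct}
Let $u$ be a weak solution. With a constant $C$ depending only on $g$ and $|\Sigma|$, the following holds.
\begin{enumerate}[(a)]
\item Every relaxed solution $\wt u$ with the same data satisfies $\|\tr\wt u\|\le C(1+\|\tr u\|)$.
\item Let $z\in\B^2$ have values in $\wh K$. Then there is a subsolution $\wt u$ with the same data as $u$ such that $\tr\wt u\in M_z$ a.e.\ and
\[
\|\wt u-u\|_E^2+\int_\Sigma[\tr\wt u-z]\le C\,\|\tr u-z\|\,(1+\|\tr u\|+\|z\|).
\]
The integrand on the left is non-negative.
\end{enumerate}
\end{lem}

\begin{proof}
For $Y\in\B$ let $u_Y$ be the weak solution with the data of $u$ and with $y(\tr u_Y)=Y$. Put $R(Y)\coloneqq s(\tr u_Y)$. Applying \eqref{eq:energy} to differences, we see that $R:\B\to\B$ is nonexpansive. In particular $\|R(Y)\|\le\|Y\|+2\|\tr u\|$. If $u_Y$ is a relaxed solution, then $\|Y\|\le k\|R(Y)\|+L|\Sigma|^{1/2}$. Since $k<1$, this proves (a).

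By Lemma \ref{lem:select}, the pointwise composition $Y\mapsto\Phi_z(R(Y))$ is a nonexpansive map of $\B$ into itself. By the same estimate it leaves a large ball invariant. A nonexpansive self-map of a closed ball in a Hilbert space has a fixed point \cite{Bro}. If $Y$ is such a point, then $\wt u\coloneqq u_Y$ satisfies $\tr\wt u\in M_z$. So it is a subsolution and $[\tr\wt u-z]\ge0$. By \eqref{eq:energy},
\[
E_{\wt u-u}(t)+\int_0^t\!\!\int_\Gamma[\tr\wt u-z]=\int_0^t\!\!\int_\Gamma\big([\tr\wt u-z]-[\tr\wt u-\tr u]\big).
\]
Since $[\cdot]$ is a quadratic form, (b) follows from (a) and the Cauchy--Schwarz inequality.
\end{proof}

Next we perturb subsolutions on the set where their trace lies in $\wh U$.

\begin{lem}\label{lem:perturb}
Let $u$ be a subsolution with trace $z$, and let $A\subseteq\Sigma$ be measurable. Assume that $z=pe$ on $A$ with measurable $p:A\to U$ and a measurable unit field $e$. Let $\zeta,\eta:A\to\R^2$ be bounded and measurable with axial values, such that $\zeta\perp\eta$ and $p-\zeta,\ p+\zeta\pm\eta\in U$ on $A$. Then there are subsolutions $\wt u_j$ with the data of $u$ such that
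\[
\|\wt u_j-u\|_E\to0\quad\text{and}\quad\liminf_{j\to\infty}\|\tr\wt u_j-z\|^2\ge\frac12\int_A|\eta|^2.
\]
\end{lem}

\begin{proof}
Extend $\zeta,\eta,e$ by zero. In the cases (E) and (M) the field $e$ is tangential, since $0\notin U$. Let $w_j,\chi_j$ be given by Proposition \ref{prop:osc} for $\xi=\zeta e$, and put $A_j\coloneqq A\cap\{\chi_j=1\}$. Replacing $(w_j,\chi_j)$ by $(-w_j,-\chi_j)$ where necessary, we may assume $\int_{A_j}|\eta|^2\ge\frac12\int_A|\eta|^2$. For each $j$ a second application of the proposition gives $w_j'$ and $\chi_j'$ with
\[
\|w_j'\|_E+\|\tr w_j'-\chi_j'1_{A_j}\eta e\|\le1/j.
\]
The function $z_j\coloneqq z+(\chi_j\zeta+\chi_j'1_{A_j}\eta)e$ has values in $\wh K$, and $\|z_j-z\|^2\ge\frac12\int_A|\eta|^2$. The weak solutions $u_j\coloneqq u+w_j+w_j'$ satisfy $\|\tr u_j-z_j\|\to0$.

Let $\wt u_j$ be obtained from $u_j$ and $z_j$ by Lemma \ref{lem:correct}. Then $\|\wt u_j-u\|_E\to0$, and along a subsequence $[\tr\wt u_j-z_j]\to0$ a.e. At a fixed point of $A$ the sequence $z_j$ takes at most three values, all of them in $\wh U$. So Lemma \ref{lem:select} (c) gives $\tr\wt u_j-z_j\to0$ a.e.\ on $A$. Finally,
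\[
|z_j-z|\le|\tr\wt u_j-z|+\min\{|\tr\wt u_j-z_j|,\,|\zeta|+|\eta|\},
\]
and the last term tends to zero in $L_2(\Sigma)$ by dominated convergence.
\end{proof}

We now fix the data. By Lemma \ref{lem:correct} (a), the traces of all relaxed solutions lie in a closed ball of $\B^2$. Let $W$ be the set of weak solutions with the given data whose trace lies in this ball, equipped with the metric $\|u-\wt u\|_E$. Let $X$ be the closure in $W$ of the set of subsolutions.

\begin{prop}\label{prop:baire}
$X$ is a nonempty complete metric space which contains all relaxed solutions. There is a dense $G_\delta$-subset of $X$ consisting of solutions for $g$.
\end{prop}

\begin{proof}
Let $(u_j)$ be a Cauchy sequence in $W$. Along a subsequence, $y(\tr u_j)$ converges weakly to some $Y$. By Proposition \ref{prop:lin} the affine maps $Y\mapsto\tr u_Y$ and $Y\mapsto(\partial_0u_Y,Gu_Y)$ are continuous, hence weakly continuous. Therefore $u_Y\in W$ and $u_j\to u_Y$. So $W$ and $X$ are complete. The same argument shows that $\tr$ is continuous from $W$ to the weak topology of $\B^2$.

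Subsolutions exist by Lemma \ref{lem:correct}, applied to a constant $z\in K$ in case (W) and to $z=0$ otherwise. Let $u$ be a relaxed solution and write $\tr u=pe$ with $p\in S$. Keep $e$ and $s(p)$, and replace $y(p)$ by $(1-\eps)y(p)+\frac\eps2(h_-+h_+)(s(p))$. This gives functions $z_\eps\in\B^2$ with values in $\wh K$ which converge to $\tr u$ as $\eps\to0$. Lemma \ref{lem:correct} shows that $u\in X$.

The function $u\mapsto\|\tr u\|$ is lower semicontinuous on $X$. By Baire's theorem its points of continuity form a dense $G_\delta$-set. Let $u$ be such a point. Weak convergence together with convergence of the norms implies strong convergence, so $\tr:X\to\B^2$ is norm continuous at $u$. Choose subsolutions $u_j\to u$. Then $\|\tr u_j-\tr u\|\to0$.

Suppose that $u$ is not a solution for $g$. Since $\wh g$ is closed, there is a rational $\delta>0$ such that
\[
A_j\coloneqq\{\dist(\tr u_j,\wh g)>3\delta\}
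\]
has measure greater than $\delta$ for all large $j$. Because $g^\mu\subseteq g$, on $A_j$ we have $\tr u_j=pe$ with $p\in U$ and $\dist(p,g)>3\delta$. At each point of $A_j$ let $(\zeta,\eta)$ be the first pair in an enumeration of $\mathbb Q^2\times\mathbb Q^2$ which satisfies the conclusion of Lemma \ref{lem:split}. This choice is measurable. Lemma \ref{lem:perturb} yields subsolutions $\wt u_j$ with
\[
\|\wt u_j-u_j\|_E\le1/j\quad\text{and}\quad\|\tr\wt u_j-\tr u_j\|^2\ge\delta^3/4.
\]
This contradicts the norm continuity of $\tr$ at $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alt}]
Existence and density follow from Proposition \ref{prop:baire}. A weak solution with trace in $\wh{g^\mu}$ is a solution for $g$. By \eqref{eq:polar} and \eqref{eq:energy} it coincides with every relaxed solution with the same data. This is alternative (i).

If there is no such weak solution, then the trace of each subsolution lies in $\wh U$ on a set of positive measure. As $U$ is open, Lemma \ref{lem:perturb} applies on a subset of positive measure with $\zeta=0$ and a small constant $\eta\neq0$. So no subsolution is isolated in $X$, and hence $X$ has no isolated points. A dense $G_\delta$-subset of a nonempty complete metric space without isolated points has no isolated points and at least the cardinality of the continuum. Thus (ii) holds.

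For the remaining assertions we use the following observation. \emph{Let $z\in\B^2$ have values in $\wh K$, with $z\in\wh U$ on a set of positive measure. If $u_j$ are weak solutions with $\tr u_j\to z$, then the data of $u_j$ are of type \textup{(ii)} for large $j$.} Otherwise they are of type (i) along a subsequence. The corresponding subsolutions $\wt u_j$ from Lemma \ref{lem:correct} then have traces in the closed set $\wh{g^\mu}$. But by Lemma \ref{lem:select} (c), a further subsequence of these traces converges to $z$ a.e.\ on $\{z\in\wh U\}$, which is impossible.

Now let $z$ be the trace of a subsolution for data of type (ii). For a sequence of data converging to these, the weak solutions with $y(\tr u_j)=y(z)$ satisfy $\tr u_j\to z$ by \eqref{eq:est}. So the data of type (ii) form an open set. If $g$ is monotone, then $g=g^\mu$ and (i) always holds. If not, there is $p\in U$ by Lemma \ref{lem:env}. We take $z=pe$, where $e$ is a measurable tangential unit field in the cases (E) and (M), and approximate $z$ by means of Lemma \ref{lem:dense}.
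\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) follows from Theorem \ref{thm:alt}. For (b) it remains to show that solvability for all data implies maximality. Under the assumptions of (b) there is a constant unit vector $e\in V$ with $\gamma e=e$. Let $p=(a,b)\in g^\mu$. Define $\varrho\in V$ by
\[
\ip{\varrho}{\phi}+\ip{G\varrho}{G\phi}=-\ip{be}{\gamma\phi}\qquad(\phi\in V).
\]
Then $u(t)\coloneqq\varrho+tae$ is a weak solution with data $(\varrho,ae,-\varrho)$ and constant trace $pe$. Let $\wt u$ be a solution for $g$ with these data. Then $[\tr\wt u-pe]\ge0$, where we use \eqref{eq:radial} in case (E). So $\wt u=u$ by \eqref{eq:energy}. Hence $pe\in\wh g$, which means $p\in g$.
\end{proof}

\section{Oscillating boundary data}

This section contains the proof of Proposition \ref{prop:osc}. We call $x_0\in\Gamma$ \emph{regular} if the Lipschitz function describing $\partial\Omega$ near $x_0$ is differentiable at the corresponding point and its gradient has a Lebesgue point there. Almost every point of $\Gamma$ is regular. We first construct a wave whose trace is concentrated near one point.

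\begin{lem}\label{lem:cell}
Let $(t_0,x_0)\in\Sigma$ with $x_0$ regular, and let $Q_r$ be the intersection of $\Sigma$ with the closed ball of radius $r$ around $(t_0,x_0)$. Let $\xi_0=(e,0)$ or $\xi_0=(0,e)$, where in the cases \textup{(E)} and \textup{(M)} $e$ is a unit vector orthogonal to $\nu(x_0)$. Let $\eps>0$. Then for all sufficiently small $r$ there are a weak solution $w$ with vanishing data and a measurable $\chi:\Sigma\to\{-1,1\}$ with
\[
\|\tr w-1_{Q_r}\chi\xi_0\|^2\le\eps|Q_r|.
\]
\end{lem}

\begin{proof}
Choose orthonormal coordinates $x=(x',x_n)$ with $x_0=0$ and $\nu(x_0)=e_n$, and with $e=e_2$ in the cases (E) and (M). Let $\Pi\coloneqq\{x_n=0\}\subseteq\R^{1+n}$, let $Q$ be the closed unit ball of $\R^{1+n}$, and write $\Box=\partial_0^2-\Delta$. Fix $\delta>0$.

\emph{Step 1: The half-space.} Put $\ell\coloneqq t+x_1$ if $\xi_0=(e,0)$, and $\ell\coloneqq x_1$ if $\xi_0=(0,e)$. Let $\varphi(\theta)=\sum_{i=1}^Ic_i\sin(i\theta)$ be a partial sum of the Fourier series of $\operatorname{sgn}\sin\theta$. Let $\alpha(t,x')$ be smooth with compact support in the open unit ball of $\Pi$. Taking $I$ large and then $\alpha$ close to the indicator function of this ball, we achieve
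\begin{equation}\label{eq:square}
\limsup_{N\to\infty}\big|\,|\alpha\varphi(N\ell)|-1_Q\big|_{L_2(\Pi)}<\delta.
\end{equation}
Let $\beta\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. Define
\begin{align*}
\psi&\coloneqq-\alpha\,\beta(\sqrt N x_n)\sum_{i=1}^I\frac{c_i}{(iN)^2}\sin(iN\ell)&&\text{if }\xi_0=(e,0),\\
\psi&\coloneqq\alpha\,\beta(x_n)\sum_{i=1}^I\frac{c_i}{(iN)^2}\exp(iNx_n)\cos(iN\ell)&&\text{if }\xi_0=(0,e),
\end{align*}
where $i$ is the summation index. Put $P\coloneqq\partial_1\psi$ in case (W), and $P\coloneqq(-\partial_2\psi,\partial_1\psi,0)$ otherwise.

Both sums solve the wave equation. The first is a glancing wave and the second is static and harmonic. So every term of $\Box\psi$ contains a derivative of a cut-off function. In the first case, $\Box P$ is therefore bounded uniformly in $N$ and supported in $|x_n|\le N^{-1/2}$. In the second case, $|\Box P|\le C\exp(Nx_n)$ for $x_n\le0$. In both cases direct differentiation gives
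\[
(\partial_0P,-\partial_nP)=\alpha\varphi(N\ell)\,\xi_0+O(1/N)\quad\text{on }\Pi.
\]
Let $\chi_0\coloneqq1$ where $\alpha\varphi(N\ell)\ge0$, and $\chi_0\coloneqq-1$ elsewhere in $\R^{1+n}$. Put $\vartheta\coloneqq\alpha\beta(x_n)\varphi(N\ell)$, taking $\beta\geq0$. Then $|\vartheta-1_Q\chi_0|=\big||\vartheta|-1_Q\big|$. Using \eqref{eq:square}, we fix $N$ so large that each of the numbers
\begin{equation}\label{eq:flat}
|\Box P|_{L_2(\{x_n<0\})},\qquad|(\partial_0P,-\partial_nP)-\vartheta\xi_0|_{L_2(\Pi)},\qquad\big||\vartheta|-1_Q\big|_{L_2(\Pi)}
\end{equation}
is less than $\delta$.

\emph{Step 2: Rescaling.} Put
\[
P_r(t,x)\coloneqq rP\Big(\frac{t-t_0}r,\frac xr\Big),\qquad\chi(t,x)\coloneqq\chi_0\Big(\frac{t-t_0}r,\frac xr\Big).
\]
For small $r$, the function $P_r$ vanishes near $t=0$ and near $\partial\Omega\setminus\Gamma$. In the cases (E) and (M) it is divergence free. Hence Green's formula reads
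\[
\ip{GP_r}{G\phi}=-\ip{\Delta P_r}{\phi}+\int_\Gamma\tau_r\cdot\phi\qquad(\phi\in V).
\]
Here $\tau_r=\partial_\nu P_r$ in case (W), and $\tau_r=\partial_\nu P_r\pm\sum_j\nu_j\grad(P_r)_j$ otherwise, with the upper sign for (E) and the lower sign for (M). In case (M) the field $\tau_r$ is tangential. In case (E) we write $\tau_r=-\sigma_r+q_r\nu$ with $\sigma_r$ tangential. In the other cases we put $\sigma_r\coloneqq-\tau_r$. Let $z_r\coloneqq(\gamma\partial_0P_r,\sigma_r)$.

Since $x_0$ is regular, the rescaled graph functions of $\partial\Omega$ converge locally uniformly to a linear function, and their gradients are bounded and converge in $L_{1,\mathrm{loc}}$. Therefore $1_{\Omega/r}\to1_{\{x_n<0\}}$ a.e., and
\begin{equation}\label{eq:blowup}
r^{-n}\int_\Sigma F\Big(\frac{t-t_0}r,\frac xr,\nu(x)\Big)\longrightarrow\int_\Pi F(t,x,e_n)\qquad(r\to0)
\end{equation}
for every bounded Borel function $F$ with compact support which is continuous outside $\partial Q\times\R^n$. In particular $r^{-n}|Q_r|\to|Q\cap\Pi|$. Now $z_r$ is a continuous function of the rescaled variables and of $\nu$. For $\nu=e_n$ this function equals $(\partial_0P,-\partial_nP)$, because the third component of $P$ vanishes identically in the cases (E) and (M). So \eqref{eq:flat} gives
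\begin{equation}\label{eq:scaled}
\limsup_{r\to0}r^{-n/2}\|z_r-1_{Q_r}\chi\xi_0\|\le2\delta,\qquad\limsup_{r\to0}r^{-n/2}|\Box P_r|_{L_1(0,T;H)}\le2\delta.
\end{equation}
In the cases (W) and (M), $P_r$ is a weak solution with data $(0,0,\Box P_r)$ and trace $z_r$.

\emph{Step 3: The normal traction in case \textup{(E)}.} The expression $q_r=2\nu\cdot\partial_\nu P_r$ vanishes identically if $\nu$ is replaced by $e_3$. So \eqref{eq:blowup} yields $\|\partial_0^jq_r\|=o(r^{n/2-j})$ for $j=0,1,2$. Define $\varrho(t)\in V$ by
\[
r^{-2}\ip{\varrho}{\phi}+\ip{G\varrho}{G\phi}=\int_\Gamma q_r\,\nu\cdot\phi\qquad(\phi\in V).
\]
The trace inequality and Korn's inequality give, for $r\le1$,
\[
|\phi|_{L_2(\partial\Omega)}^2\le C|\phi|_H|\phi|_{H^1}\le Cr\big(r^{-2}|\phi|_H^2+|G\phi|^2\big).
\]
It follows that $r^{-3/2}|\partial_0^j\varrho|_H+r^{-1}|\gamma\partial_0^j\varrho|_B\le C|\partial_0^jq_r|_{L_2(\Gamma)}$ at each time. Since $\varrho$ vanishes for $|t-t_0|\ge r$, we obtain
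\[
|\partial_0^2\varrho-r^{-2}\varrho|_{L_1(0,T;H)}+\|\gamma\partial_0\varrho\|=o(r^{n/2}).
\]
The function $P_r-\varrho$ is a weak solution with source $\Box P_r-\partial_0^2\varrho+r^{-2}\varrho$ and trace $z_r-(\gamma\partial_0\varrho,0)$. This source and this trace still satisfy the bounds \eqref{eq:scaled}.

\emph{Step 4: The source.} From the weak solution just obtained we subtract the weak solution with the same data and $y=0$. The difference $w$ has vanishing data. By \eqref{eq:est} and \eqref{eq:scaled},
\[
\limsup_{r\to0}r^{-n/2}\|\tr w-1_{Q_r}\chi\xi_0\|\le C\delta
\]
with $C$ independent of $\delta$. Since $\delta$ was arbitrary, the lemma follows.
\end{proof}

The errors of different waves from Lemma \ref{lem:cell} need not have disjoint supports. We add the waves with suitable signs.

\begin{proof}[Proof of Proposition \ref{prop:osc}]
Let $\eps>0$. Almost every point $(t_0,x_0)$ of $\{\xi\ne0\}$ is an $L_2$-Lebesgue point of $\xi$ such that $x_0$ is regular and $\xi(t_0,x_0)$ is a multiple of a pair $\xi_0$ as in Lemma \ref{lem:cell}. At such a point, and for all small $r$, there are thus $w$ and $\chi$ with $\|\tr w-1_{Q_r}\chi\xi\|^2\le\eps|Q_r|$.

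By the Vitali covering theorem for Radon measures \cite[Theorem 2.8]{Mat}, countably many pairwise disjoint sets $Q_r$ of this kind cover almost all of $\{\xi\neq0\}$. We choose finitely many of them, $Q^1,\dots,Q^J$, such that the integral of $|\xi|^2$ outside their union is at most $\eps$. Let $w^i,\chi^i$ be the corresponding functions and $d^i\coloneqq\tr w^i-1_{Q^i}\chi^i\xi$. The mean of $\|\sum_i\kappa_id^i\|^2$ over all $\kappa\in\{-1,1\}^J$ equals
\[
\sum_i\|d^i\|^2\le\eps|\Sigma|.
\]
Choose $\kappa$ for which this bound holds. Put $w\coloneqq\sum_i\kappa_iw^i$, and put $\chi\coloneqq\kappa_i\chi^i$ on $Q^i$ and $\chi\coloneqq1$ elsewhere. Then
\[
\|\tr w-\chi\xi\|\le\sqrt\eps\,(1+|\Sigma|^{1/2}).
\]
Finally $[\chi\xi]=0$, so \eqref{eq:energy} gives $\|w\|_E^2\le\int_\Sigma\big|[\tr w]-[\chi\xi]\big|$. This tends to zero with $\eps$.
\end{proof}

\section{Examples}

\subsection{Boundary damping}

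We consider case (W). By Remark \ref{rem:onto}, our results apply to every continuous feedback of linear growth.

\begin{cor}
Let $\beta:\R\to\R$ be continuous, with $c\le\beta(a)/a\le C$ for some $c,C>0$ and all large $|a|$. Then the wave equation with the boundary condition $\partial_\nu u+\beta(\partial_0u)=0$ on $\Gamma$ has a solution for all data. The solution is unique for all data if and only if $\beta$ is nondecreasing.
\end{cor}

It is instructive to compare this with a string which is fixed at one end and subject to the law $g$ at the other. There $s(\tr u)$ is the Riemann invariant arriving at the boundary, which for short times is prescribed by the data. So solvability for all data requires $1+g$ to be onto. On the other hand, the problem is uniquely solvable along characteristics whenever $g$ has the form $\{y=h(s)\}$ with $h$ continuous and of linear growth, see \cite{CMM}.

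\begin{example}
Let $\beta(a)=a+\frac32\sin a$. This law is analytic and Lipschitz continuous, and $a\beta(a)\ge a^2/2$. Since $a+\beta(a)$ is strictly increasing, the problem for the string is uniquely solvable. But $\beta$ is not monotone. So on every bounded Lipschitz domain of dimension $n\ge2$ there is a smooth, compactly supported force for which a continuum of solutions starts from rest.
\end{example}

\begin{example}
For $c\ge0$ consider the discrete boundary law
\[
g_c\coloneqq\{(j,\,j+(-1)^jc)\,|\,j\in\mathbb Z\}.
\]
For the string, no $g_c$ admits solutions for all data. If $n\ge2$ and $\Gamma_0=\emptyset$, then solutions exist for all data if and only if $c>3/2$. Indeed, for $c\le3/2$ the point $(-\frac12,-\frac12)$ lies in $g_c^\mu\setminus g_c$. Conversely, let $(a,b)\in g_c^\mu$. There are an even $j<a$ and an odd $l>a$ with $l-j\le3$. Then $j+c\le b\le l-c$, so $c\le3/2$. Hence $g_c^\mu=\emptyset$ for $c>3/2$, and Theorem \ref{thm:main} (b) gives the claim.
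\end{example}

\subsection{Slip-rate dependent friction}

Let $\mathcal F:[0,\infty)\to[0,\infty)$ be continuous, with $c\le\mathcal F(r)/r\le C$ for some $c,C>0$ and all large $r$. In case (E), $v$ is the slip rate and $-\sigma$ is the friction force. We impose the law
\begin{equation}\label{eq:friction}
|\sigma|\le\mathcal F(0)\ \text{ where }v=0,\qquad\sigma=\mathcal F(|v|)\frac v{|v|}\ \text{ where }v\neq0.
\end{equation}
It says that $\sigma$ lies in the Clarke subdifferential of $v\mapsto\int_0^{|v|}\mathcal F$. So the problem is a dynamic hemivariational inequality of the kind studied in \cite{MOS}, but without a viscosity term. Condition \eqref{eq:friction} is equivalent to $(v,\sigma)\in\wh g$ for
\[
g\coloneqq\big(\{0\}\times[-\mathcal F(0),\mathcal F(0)]\big)\cup\{\pm(r,\mathcal F(r))\,|\,r\ge0\}.
\]
This is a boundary law, and it is maximal by Remark \ref{rem:onto}.

\begin{cor}
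The equations of isotropic linear elastodynamics with the friction law \eqref{eq:friction} have a solution for all data. The solution is unique for all data if and only if $\mathcal F$ is nondecreasing. The same holds for Maxwell's equations with the absorbing boundary condition \eqref{eq:friction}.
\end{cor}

In case (E), a prescribed time-independent normal load in $L_2(\Gamma)$ can be included by subtracting a static displacement and changing the source, as in the proof of Theorem \ref{thm:main}. The corollary covers the Stribeck curves
\[
\mathcal F(r)=\mathcal F_d+(\mathcal F_s-\mathcal F_d)\exp(-r)+\eps r\qquad(\mathcal F_s>\mathcal F_d>0,\ \eps>0).
\]
Solutions always exist, and they are unique for all data exactly if $\eps\ge\mathcal F_s-\mathcal F_d$.

\begin{rem}
Coercivity is used to keep both components of the trace in $L_2(\Sigma)$. Our results do not cover bounded friction laws, such as the case $\eps=0$ above. Nor do they cover friction bounds depending on an unknown normal stress.
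\end{rem}

\end{document}
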